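\documentclass[11pt,oneside]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\mc}{\mathcal}
\newcommand{\wt}{\widetilde}
\newcommand{\bs}{\bar\sigma}
\newcommand{\con}{\mathbin{\lrcorner}}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\At}{At}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Stab}{Stab}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
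\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title{Derived equivalent singular Irreducible Symplectic Varieties are birational}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ and $Y$ be projective irreducible symplectic varieties with $\Q$-factorial terminal singularities and $b_2\ge5$. It is shown that if $X$ is singular and $D^b(X)\cong D^b(Y)$, then $X$ and $Y$ are birational. There is no restriction on the deformation type or on the dimension of the singular locus. In particular, the result applies to the moduli spaces of semistable objects on K3 surfaces and on Kuznetsov components of cubic fourfolds that have no symplectic resolution. For smooth moduli spaces the corresponding statement is false. The difference comes from a relation in the Hochschild cohomology ring, produced by the symplectic leaves, which prevents an equivalence from exchanging commutative and non-commutative deformations.
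\end{abstract}

\maketitle

\section*{Introduction}

Moduli spaces of sheaves on K3 surfaces and derived equivalences have been studied together since Mukai \cite{Muk87} showed that a two-dimensional fine moduli space is derived equivalent to the underlying surface, and in general not isomorphic to it. A smooth projective variety with ample or anti-ample canonical class is determined by its derived category \cite{BO01}, and one of general type is determined up to birational equivalence \cite{Kaw02}. Hyper-K\"ahler manifolds are at the opposite extreme. Derived equivalent K3 surfaces have derived equivalent Hilbert schemes of points \cite{Plo07}, and these are often not birational \cite{MMY20}. Other equivalences come from Poincar\'e sheaves on Lagrangian fibrations \cite{Ari13,ADM16}. Such equivalences mix the commutative deformations of a manifold with its deformation quantization \cite{Tod09}. By the work of Taelman \cite{Tae23}, their action on cohomology is governed by an orthogonal group.

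Many features of hyper-K\"ahler manifolds extend to irreducible symplectic varieties, their singular counterparts in the decomposition theorem. This is especially so for the minimal models, i.e., the varieties with $\Q$-factorial terminal singularities: their deformations are unobstructed and locally trivial \cite{Nam06}, and for $b_2\ge 5$ they satisfy a global Torelli theorem \cite{BL22} and the cone conjecture \cite{LMP24}. The basic examples are the moduli spaces with non-primitive Mukai vector which are not of OG10-type. For sheaves on K3 surfaces these were studied by Kaledin--Lehn--Sorger \cite{KLS06} and Perego--Rapagnetta \cite{PR23}. Sacc\`a \cite{Sac23} treated Bridgeland moduli spaces on twisted K3 surfaces and on Kuznetsov components of cubic fourfolds. She proved that they are factorial terminal irreducible symplectic varieties whose second cohomology is described by the Mukai lattice, exactly as in the smooth case.

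The purpose of this paper is to show that for derived categories the analogy with the smooth case breaks down, and is replaced by a rigidity statement. \emph{If $X$ and $Y$ are derived equivalent projective irreducible symplectic varieties with $\Q$-factorial terminal singularities, $b_2(X)\ge5$, and $X$ is not smooth, then $X$ and $Y$ are birational} (Theorem \ref{main}). More precisely, every equivalence sends the class of the generic point of $X$, up to sign, to the class of its image under a birational map. It follows that the derived category determines the deformation type and the Hodge lattice $H^2(X,\Z)$, that $X$ has finitely many partners of this kind, and that no Poincar\'e sheaf of a Lagrangian fibration on $X$ induces an equivalence (Corollary \ref{cor general}). The singular locus is allowed to have any dimension. This matters for the moduli spaces above (Corollary \ref{cor moduli}), where its dimension is more than half of the dimension of the variety. We do not address the converse question of which birational models are derived equivalent.

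Section \ref{sect notation} fixes the notation and collects the known results that we use. In Section \ref{sect leaves} we show that a symplectic leaf forces a relation in the Hochschild cohomology ring that does not hold for manifolds. In Section \ref{sect invariance} we use it to prove that every equivalence preserves the hyperplane of locally trivial classes in $\HH^2$ (Theorem \ref{thm lt}). In Section \ref{sect deform} we deduce that the transforms of points deform to all orders with the variety. This uses the semiregularity method of Bloch \cite{Blo72} and Buchweitz--Flenner \cite{BF03}, applied to the whole family of transforms. The birational map is constructed in Section \ref{sect birational}. The idea of simplifying an equivalence on the generic fiber of a formal deformation in a twistor direction is due to Huybrechts--Macr\`i--Stellari \cite{HMS09}, who used it for K3 surfaces; compare also the filtered equivalences of Lieblich--Olsson \cite{LO15}. Section \ref{sect moduli} contains the application to moduli spaces.

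\section{Notation, background, and the results used}\label{sect notation}

We work over $\C$. We write $D^b(X)$ for the bounded derived category of coherent sheaves, $G_0(X)$ for its Grothendieck group, $\LL_X$ for the cotangent complex, $T_X$ for the sheaf of derivations, and $\Omega^{[p]}_X$ for the sheaf of reflexive $p$-forms.

\subsection{Irreducible symplectic varieties}\label{subsect isv}
A normal projective variety is \emph{irreducible symplectic} if its smooth locus has a symplectic form $\sigma$ that extends to a resolution, and if the reflexive forms on every quasi-\'etale cover are polynomials in $\sigma$. \emph{Throughout, $X$ and $Y$ are irreducible symplectic varieties of dimension at least $4$ with $\Q$-factorial terminal singularities.} We set $\dim X=2n$, and we let $\wt X\to X$ be the functorial resolution.

We refer to \cite[\S\S3--5]{BL22} for the following facts. The variety $X$ has rational singularities, $\omega_X\cong\OO_X$, and all reflexive forms extend to $\wt X$. Hence $H^*(X,\OO_X)=\C[\bs]/(\bs^{n+1})$. The Hodge structure on $H^2$ is pure, with
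\[
H^2(X,\C)=\C\sigma\oplus H^{1,1}(X)\oplus\C\bs,\qquad H^{1,1}(X)=H^1(X,\Omega_X^{[1]}).
\]
The Beauville--Bogomolov form $q$, with bilinear form $(\cdot,\cdot)$, is non-degenerate. The classes $\sigma$ and $\bs$ are isotropic and orthogonal to $H^{1,1}(X)$, and $\int\alpha^{2n}$ is a fixed non-zero multiple of $q(\alpha)^n$.

The inverse of $\sigma$ extends to a Poisson bracket $\pi\in\Hom(\Omega^2_X,\OO_X)$. Suppose that $X$ is singular, and let $Z$ be an irreducible component of $\Sing X$ of maximal dimension. By \cite[Thm.~2.3]{Kal06}, a dense open subset of $Z$ is a symplectic leaf, along which $X$ is formally the Poisson product of the leaf and a transversal slice. Thus $\dim Z=2s$ is even, and terminality gives $s\le n-2$ \cite{Nam01}. By the product decomposition, the symplectic form of the leaf is the pullback of $\sigma$ in the sense of \cite{Keb13}. In particular it extends to the functorial resolution $\wt Z$, where it represents the pullback of the cohomology class $\sigma$.

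\subsection{Locally trivial deformations}\label{subsect def}
The Kuranishi space of locally trivial deformations of $X$ is smooth with tangent space $H^1(X,T_X)$, and its period map is a local isomorphism to the quadric $q=0$ \cite[\S\S4--5]{BL22}. By \cite{Nam06} all deformations of $X$ are locally trivial, so $\Ext^1(\LL_X,\OO_X)=H^1(X,T_X)$. Contraction with $\sigma$ is an isomorphism
\[
H^1(X,T_X)\longrightarrow H^{1,1}(X),\qquad \eta\longmapsto\eta^\flat .
\]
We call $\eta$ \emph{isotropic} if $q(\eta^\flat)=0$.

Let $\nu:W\to X$ be either $\wt X\to X$ or $\wt Z\to X$. A locally trivial deformation of $X$ induces one of $Z$, and both have simultaneous resolutions \cite[Lem.~4.9]{BL22}. So $\eta\in H^1(X,T_X)$ determines a class $\wt\eta\in H^1(W,T_W)$. We denote by $D_\eta$ the contraction with $\wt\eta$. It is a derivation of $H^*(W,\C)=\bigoplus H^b(W,\Omega^p_W)$, and $\int_W\circ\, D_\eta=0$. We omit $\nu^*$ from the notation for cohomology classes and line bundles.

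\begin{lemma}\label{lem D}
\begin{enumerate}
\item The classes $\eta$ and $\wt\eta$ have the same image in $\Ext^1(L\nu^*\LL_X,\OO_W)$.
\item $D_\eta$ kills the Chern character of every coherent sheaf that extends flatly to the first order deformation $\wt\eta$. In particular it kills the Chern classes of $W$.
\item $D_\eta\sigma=\eta^\flat$, $\ D_\eta\bs=0$, and $D_\eta\alpha=-\frac{(\eta^\flat,\alpha)}{(\sigma,\bs)}\,\bs$ for $\alpha\in H^{1,1}(X)$.
\item If $\alpha\in H^2(X,\C)$ is isotropic, then $\alpha^{n+1}=0$ in $H^*(\wt X,\C)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Item (1) says that the morphism $\nu$ deforms, and (2) is \cite[\S4]{BF03}. The map $\nu^*$ is a morphism of variations of Hodge structure, and the derivative of the period map of $X$ is skew for $q$. This gives (3). Finally, (4) holds for the symplectic form of every small deformation of $X$, because $F^{2n+2}=0$. The multiples of these classes are Zariski dense in the cone $q=0$.
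\end{proof}

\subsection{Hochschild cohomology}\label{subsect HH}
Let $\HH^*(X)=\Ext^*_{X\times X}(\OO_\Delta,\OO_\Delta)$, a graded commutative ring under composition. For any variety, the exponential of the universal Atiyah class gives a functorial decomposition \cite{BF08}
\begin{equation}\label{HKR}
L\Delta^*\OO_\Delta\cong\bigoplus_p\textstyle\bigwedge^p\LL_X[p].
\end{equation}
We use it only as an additive decomposition. By \S\ref{subsect def} it gives
\[
\HH^2(X)=\C\pi\oplus H^1(X,T_X)\oplus\C\bs ,
\]
so that $\dim\HH^2(X)=b_2(X)$. A class in $\HH^2(X)$ acts on every perfect complex $E$ by an element of $\Ext^2(E,E)$. The class $\eta\in H^1(X,T_X)$ acts by $\eta\con\At(E)$, the obstruction to deforming $E$ along $\eta$.

\begin{defin}
The hyperplane of \emph{locally trivial classes} is $\HH^2_{lt}(X)=H^1(X,T_X)\oplus\C\bs$.
\end{defin}

An exact $\C$-linear equivalence $D^b(X)\cong D^b(Y)$ restricts to perfect complexes, where it is given by a Fourier--Mukai kernel \cite[\S9]{LO10}. By an \emph{equivalence} $\Phi$ we will always mean such a Fourier--Mukai equivalence. It induces equivalences after taking products with a variety and after extending the ground field, and it induces a ring isomorphism $\Phi:\HH^*(X)\to\HH^*(Y)$ compatible with the action on objects \cite{Toe07}. Comparing Serre functors and $\HH^2$ gives $\dim Y=2n$ and $b_2(Y)=b_2(X)$.

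Tensoring by a line bundle $L$ changes the universal Atiyah class by $c_1(L)$. This autoequivalence therefore preserves $\HH^2_{lt}(X)$, where it acts by
\begin{equation}\label{twist}
\bs\longmapsto\bs,\qquad \eta\longmapsto\eta\pm\frac{(\eta^\flat,c_1(L))}{(\sigma,\bs)}\,\bs .
\end{equation}

\section{Relations coming from symplectic leaves}\label{sect leaves}

When $X$ is smooth, $\HH^*(X)$ is isomorphic to the cohomology ring, and the relations among classes of degree two are invariant under an orthogonal group \cite{Tae23}. The first relation below is of this kind. The second one has no smooth counterpart.

\begin{prop}\label{prop relations}
Let $\eta\in H^1(X,T_X)$ be isotropic. The following hold in $\HH^*(X)$.
\begin{enumerate}
\item $(\eta+c\,\bs)^{n+1}=0$ for all $c\in\C$.
\item If $X$ is singular and $\dim\Sing X=2s$, then $\bs^{\,n-s}\,\pi\,\eta^s=0$.
\end{enumerate}
\end{prop}

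We will compute these products on a smooth variety mapping to $X$. Let $\nu:W\to X$ be as in \S\ref{subsect def} and set $\dim W=2d$. The pullback $\sigma_W$ of $\sigma$ is generically non-degenerate, so $\sigma_W^d$ is a non-zero section of $\omega_W$. Let $\Gamma\subset W\times X$ be the graph of $\nu$. Since
\[
L(\nu\times1)^*\OO_{\Delta_X}=\OO_\Gamma=R(1\times\nu)_*\OO_{\Delta_W},
\]
for every line bundle $M$ on $W$ we have maps
\[
\nu^\sharp:\HH^*(X)\to\Ext^*(\OO_\Gamma,\OO_\Gamma),\qquad
\nu_\sharp:\Ext^*(\OO_{\Delta_W},\Delta_*M)\to\Ext^*(\OO_\Gamma,\OO_\Gamma\otimes M).
\]
They are induced by functors, so they respect composition. By adjunction and \eqref{HKR},
\[
\Ext^k(\OO_\Gamma,\OO_\Gamma\otimes M)=\bigoplus_p\Ext^{k-p}_W(L\nu^*\textstyle\bigwedge^p\LL_X,M).
\]
In these terms $\nu^\sharp$ is pullback, and $\nu_\sharp$ is composition with $L\nu^*\bigwedge^p\LL_X\to\Omega^p_W$. In particular, by Lemma \ref{lem D}(1),
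\begin{equation}\label{compat}
\nu^\sharp(\eta)=\nu_\sharp(\wt\eta),\qquad\nu^\sharp(\bs)=\nu_\sharp(\nu^*\bs).
\end{equation}

\begin{lemma}\label{lem gysin}
Let $Q\in\HH^*(X)$. If $\sigma_W^d\circ\nu^\sharp(Q)=0$ in $\Ext^*(\OO_\Gamma,\OO_\Gamma\otimes\omega_W)$, then $\bs^{\,n-d}Q=0$.
\end{lemma}

\begin{proof}
Consider the composition
\[
g:\ \OO_X\xrightarrow{\ \sigma_W^d\ }R\nu_*\omega_W\xrightarrow{\ \text{trace}\ }\omega_X[2n-2d]\cong\OO_X[2n-2d].
\]
By adjunction, the hypothesis says that $Q$ becomes zero when it is composed with $\Delta_*$ of the first arrow. Hence $gQ=0$. The class $g\in H^{2n-2d}(X,\OO_X)$ is Serre dual to the functional $\gamma\mapsto\int_W\sigma_W^d\wedge\nu^*\gamma$ on $H^{2d}(X,\OO_X)$. On $\bs^d$ this functional takes the value $\int_W(\sigma_W\bs_W)^d\ne0$. So $g$ is a non-zero multiple of $\bs^{\,n-d}$.
\end{proof}

\begin{lemma}\label{lem smooth}
Identify $\Ext^*(\OO_{\Delta_W},\Delta_*\omega_W)=\bigoplus H^b(W,\bigwedge^pT_W\otimes\omega_W)$ with $H^*(W,\C)$ by \eqref{HKR}. Then composition with $\wt\eta$ is $\pm D_\eta$, and composition with $\nu^*\bs$ is multiplication by $\bs$.
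\end{lemma}

\begin{proof}
Since $W$ is smooth and projective, this $\HH^*(W)$-module is the Hochschild homology of $W$. By \cite[Thm.~1.4]{CRV12}, the module structure is contraction of forms with polyvector fields, once the Hochschild--Kostant--Rosenberg isomorphisms are twisted by the square root of the Todd class. Our identification differs from the twisted one by multiplication by an invertible characteristic class of $W$ \cite{Mar09}. By Lemma \ref{lem D}(2), this multiplication commutes with $D_\eta$. The twist does not affect $\wt\eta$ itself, because $D_\eta c_1(W)=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop relations}]
Since $\eta$ is isotropic, Lemma \ref{lem D}(3) gives $D_\eta\eta^\flat=0$. Hence on $W$
\begin{equation}\label{powers}
D_\eta^k\,\sigma^j=j(j-1)\cdots(j-k+1)\,\sigma^{j-k}(\eta^\flat)^k,
\end{equation}
which is zero for $k>j$.

(1) Take $W=\wt X$. By Lemma \ref{lem D}(4), $(\eta^\flat+c\bs)^{n+1}=0$ for all $c$, so $(\eta^\flat)^k\bs^{\,n+1-k}=0$ for all $k$. Thus $\bs^{\,n+1-k}D_\eta^k\sigma^n=0$. By \eqref{compat} and Lemma \ref{lem smooth}, $\sigma_W^n\circ\nu^\sharp(\bs^{\,n+1-k}\eta^k)=0$. Now apply Lemma \ref{lem gysin} with $d=n$.

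(2) Take $W=\wt Z$. The class $\sigma_W^s\circ\nu^\sharp(\pi)$ lies in the summand $\Hom(\nu^*\Omega_X^2,\omega_W)$, so it is determined by its value at the generic point of $W$. There $Z$ is a symplectic leaf, which means that $\pi$ is tangent to $Z$ and restricts to the inverse of $\sigma_W$. If $s=0$, the class is therefore zero. If $s>0$, it sends a $2$-form $\gamma$ to $\pm s\,\nu^*\gamma\wedge\sigma_W^{s-1}$, so it equals $\pm s\,\nu_\sharp(\sigma_W^{s-1})$. In this case \eqref{compat}, Lemma \ref{lem smooth} and \eqref{powers} give
\[
\sigma_W^s\circ\nu^\sharp(\pi\,\eta^s)=\pm s\,\nu_\sharp\big(D_\eta^s\,\sigma^{s-1}\big)=0 .
\]
In both cases we conclude by Lemma \ref{lem gysin} with $d=s$.
\end{proof}

\section{Invariance of the locally trivial classes}\label{sect invariance}

This section is devoted to the following result.

\begin{thm}\label{thm lt}
Suppose that $X$ is singular and $b_2(X)\ge5$. Then every equivalence $\Phi:D^b(X)\to D^b(Y)$ maps $\HH^2_{lt}(X)$ onto $\HH^2_{lt}(Y)$.
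\end{thm}

We will transport the relations of Proposition \ref{prop relations} to $Y$ and test them on the smooth locus $U\subset Y$. Set
\[
V=H^2(Y,\C),\qquad e=\bs_Y\in V,\qquad a=(e,\cdot)\in V^\vee .
\]
Thus $e^\perp=\ker a=H^{1,1}(Y)\oplus\C e$.

By \cite{CV10}, the Hochschild--Kostant--Rosenberg map twisted by the square root of the Todd class is a ring isomorphism $\HH^*(U)\cong\bigoplus H^b(U,\bigwedge^pT_U)$. Identifying $T_U$ with $\Omega^1_U$ by the symplectic form, we obtain a ring homomorphism
\[
\rho:\HH^*(Y)\longrightarrow\HH^*(U)\cong\bigoplus H^b(U,\Omega^p_U).
\]
Since $Y$ is Cohen--Macaulay and smooth in codimension three, $H^2(U,\OO_U)=\C e$. Also $H^1(Y,\Omega^{[1]}_Y)$ injects into $H^1(U,\Omega^1_U)$, so $V$ is a subspace of the target of $\rho$. In degree two the Todd twist only adds an element of $H^2(U,\OO_U)$ to $\pi$. Hence $\rho$ restricts to an isomorphism $\HH^2(Y)\cong V$ that maps $\HH^2_{lt}(Y)$ onto $e^\perp$.

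For $R\in\Sym V$, let $\partial_R$ be the corresponding constant coefficient differential operator on polynomial functions on $V$.

\begin{lemma}\label{lem test}
Let $0\le s\le n-2$ be such that $\dim\Sing Y\le2s$. Suppose that $R\in\Sym^{n+1}V$ maps to zero in $\bigoplus H^b(U,\Omega_U^p)$. Then $\partial_RG_\alpha=0$ for all $\alpha\in e^\perp$, where
\[
G_\alpha(v)=a(v)^s\,(\alpha,v)\,q(v)^{n-s-1}.
\]
\end{lemma}

\begin{proof}
Choose $2s+1$ ample hypersurfaces whose intersection misses $\Sing Y$, and let $N$ be the union of their complements. Coherent cohomology of $N$ vanishes in degrees $>2s$. In the ring $\bigoplus H^b(Y,\Omega^{[p]}_Y)$ the class $e^s\alpha$ has components only in degrees $b\ge2s+1$, so it vanishes on $N$. The class $R$ vanishes on $U$, and $Y=N\cup U$. Hence $R\,e^s\alpha=0$ in this ring. Pulling back to $\wt Y$ we find $\int R\,e^s\alpha\,v^{n-s-2}=0$ for all $v\in V$. By the Fujiki relation this says that $\partial_R\partial_e^s\partial_\alpha\,q^n=0$. Since $a(e)=a(\alpha)=0$, the polynomial $\partial_e^s\partial_\alpha q^n$ is a non-zero multiple of $G_\alpha$.
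\end{proof}

\begin{proof}[Proof of Theorem \ref{thm lt}]
Replacing $\Phi$ by its inverse if necessary, we may assume that $2s:=\dim\Sing X\ge\dim\Sing Y$. Let $\varphi=\rho\circ\Phi$. Both subspaces in the statement are hyperplanes, so it is enough to show that $a\circ\varphi$ vanishes on $\HH^2_{lt}(X)$.

Suppose that it does not. We may assume that $a\circ\varphi$ is non-zero on $H^1(X,T_X)$. Indeed, otherwise it is non-zero on $\bs$, and by \eqref{twist} it suffices to precompose $\Phi$ with the tensor product by an ample line bundle.

Since $b_2(X)\ge5$, the cone of isotropic classes in $H^1(X,T_X)$ is irreducible and spans this space. So the isotropic classes $\eta$ with $a(\varphi(\eta))\ne0$ also span $H^1(X,T_X)$. Let $\eta$ be one of them, and set
\[
x=\varphi(\bs),\qquad u=\varphi(\eta),\qquad z=\varphi(\pi).
\]
We will show both that $(x,z)\neq0$ and that $(x,z)=0$.

\emph{Step 1: the plane spanned by $x$ and $u$ is totally isotropic, and $(x,z)\ne0$.} Let $w=u+cx$, with $c$ such that $a(w)\ne0$. By Proposition \ref{prop relations}(1) and Lemma \ref{lem test}, the polynomial
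\[
t\longmapsto G_e(v+tw)=a(v+tw)^{s+1}q(v+tw)^{n-s-1}
\]
has degree at most $n$. If $q(w)\ne0$, its degree is $2n-s-1\ge n+1$. Hence $q(u+cx)=0$ for all but at most one $c$, which proves the first claim. Letting $\eta$ vary, we see that $x$ is orthogonal to the hyperplane $\varphi(\HH^2_{lt}(X))$. Since $x\ne0$ and $z$ lies outside this hyperplane, $(x,z)\ne0$.

\emph{Step 2: $(x,z)=0$.} By Proposition \ref{prop relations}(2) and Lemma \ref{lem test},
\begin{equation}\label{key}
\partial_z\,\partial_x^{\,n-s}\,\partial_u^{\,s}\,G_\alpha=0\qquad\text{for all }\alpha\in e^\perp .
\end{equation}
For $v\in V$, consider the linear form $\ell_v=t(x,v)+r(u,v)$ in two variables $t,r$. By Step 1,
\[
G_\alpha(v+tx+ru)=\big(a(v)+\ell_e\big)^s\big((\alpha,v)+\ell_\alpha\big)\big(q(v)+2\ell_v\big)^{n-s-1}.
\]
This has degree at most $n$ in $(t,r)$. Up to a non-zero constant, $\partial_x^{n-s}\partial_u^sG_\alpha(v)$ is therefore the coefficient of $t^{n-s}r^s$ in $\ell_e^s\ell_\alpha\ell_v^{n-s-1}$. So \eqref{key} says that the coefficient of $t^{n-s}r^s$ in $\ell_e^s\,\ell_\alpha\,\ell_z\,\ell_v^{n-s-2}$ vanishes.

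The vectors $e,x,u$ are linearly independent, because $x$ and $u$ span an isotropic plane and $(e,u)\ne0$. We can thus choose $v$ with $\ell_v=t$, and $\alpha\in e^\perp$ with $\ell_\alpha$ equal to either $t$ or $r$. Setting $r=1$, we conclude that the coefficients of $t$ and $t^2$ vanish in
\[
(1+\lambda t)^s(c_0+c_1t),\qquad\text{where }\ \lambda=\frac{a(x)}{a(u)},\quad c_0=(u,z),\quad c_1=(x,z).
\]
The first condition is $c_1=-s\lambda c_0$. The second one then becomes $\frac{s(s+1)}2\lambda^2c_0=0$. Hence $s\lambda c_0=0$ and $c_1=0$, contradicting Step 1.
\end{proof}

\section{Deforming the transforms of points}\label{sect deform}

In this section $\Phi:D^b(X)\to D^b(Y)$ is an equivalence that maps $\HH^2_{lt}(X)$ onto $\HH^2_{lt}(Y)$, and $\Psi$ is its inverse. We make no assumption on $b_2$, and the varieties may be smooth.

For a non-empty affine open subset $S$ of the smooth locus $U\subset Y$, let
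\[
E_S=(\Psi\boxtimes\mathrm{id})(\OO_{\Delta}|_{Y\times S}).
\]
This is a perfect complex on $X\times S$ whose fiber over $y$ is $\Psi(\OO_y)$. Since $\Psi\boxtimes\mathrm{id}$ is an $S$-linear equivalence, there is an isomorphism of algebras
\begin{equation}\label{ext}
\Ext^*(E_S,E_S)\cong\HH^*(S)=\Gamma(S,\textstyle\bigwedge^*T_S),
\end{equation}
compatible with shrinking $S$. It has the following properties.
\begin{enumerate}
\item[(a)] The Kodaira--Spencer class of the family $E_S$ along a vector field $v$ on $S$ is $\pm v$. Indeed, this is so for the diagonal.
\item[(b)] A class $\zeta\in\HH^2(X)$ acts on $E_S$ by the restriction of $\Phi(\zeta)$ to $S$. In particular every $\eta\in H^1(X,T_X)$ acts by zero.
\item[(c)] The trace $\Ext^{2n}(E_S,E_S)\to H^{2n}(X,\OO_X)\otimes\OO(S)\cong\OO(S)$ is given by a non-zero constant multiple of $\sigma_Y^n$. Indeed, by Serre duality it is non-zero on each fiber, and it defines a $2n$-form on all of $U$.
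\end{enumerate}

Let $\mc X$ be a locally trivial deformation of $X$ over a disc with coordinate $t$, with simultaneous resolution $\nu:\wt{\mc X}\to\mc X$. Set $A_j=\C[t]/(t^j)$. The restrictions $\mc X_j$ and $\wt{\mc X}_j$ to $\Spec A_j$ are algebraic by GAGA.

\begin{prop}\label{prop lift}
The complex $E_S$ extends to a compatible system of perfect complexes on the schemes $\mc X_j\times S$, $j\ge1$.
\end{prop}

\begin{proof}
Assume by induction that, for every $S$, the complex $E_S$ has an extension $E_{S,j}$ to $\mc X_j\times S$. By \cite[Thm.~3.1.1]{Lie06}, the obstruction to extending it to $\mc X_{j+1}\times S$ is a class $o_S\in\Ext^2(E_S,E_S)=\Gamma(S,\bigwedge^2T_S)$, and at each order the extensions are permuted transitively by $\Ext^1(E_S,E_S)$. We have to show that $o_S=0$.

\emph{Step 1: $o_S=c\,\pi_Y$ for a constant $c$.} By (a) and induction on the order, any two extensions of $E_S$ to $\mc X_j\times S$ differ by pullback under an $A_j$-automorphism of $S\times\Spec A_j$ that is the identity modulo $t$. Since $S$ is smooth and affine, such an automorphism lifts to $A_{j+1}$, so it does not change the obstruction. Hence $o_S$ does not depend on the choice of $E_{S,j}$. The classes $o_S$ therefore glue to an element of $H^0(U,\bigwedge^2T_U)=\C\pi_Y$.

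\emph{Step 2: a formula for $c$.} Write $A=A_j$ and $F=L\nu^*E_{S,j}$. Let $\kappa\in H^1(\wt{\mc X}_j,T_{\wt{\mc X}_j/A})$ be the Kodaira--Spencer class. It classifies the pullback of $\wt{\mc X}_{j+1}$ under $A_{j+1}\to A[\epsilon]$, $t\mapsto t+\epsilon$, and $\kappa\con\At(F)$ is the obstruction to extending $F$ to this pullback. The homomorphism sends $t^j$ to $jt^{j-1}\epsilon$, so functoriality of obstructions gives
\[
\kappa\con\At(F)=\pm j\,t^{j-1}\nu^*o_S .
\]
Compose with $\At(F)^{2n-2}$ and take the trace. By \cite[\S4]{BF03}, in the relative Hodge cohomology of $\wt{\mc X}_j\times S$ over $A$ we get
\begin{equation}\label{semireg}
\kappa\con\ch_{2n-1}(F)=\pm\frac{j\,t^{j-1}}{(2n-2)!}\tr\big(\At(L\nu^*E_S)^{2n-2}\circ\nu^*o_S\big).
\end{equation}

Let $\sigma_t$ be a relative $2$-form on $\wt{\mc X}$ extending $\sigma$. Multiply \eqref{semireg} by $\sigma_t^n$ and integrate over $\wt{\mc X}_j$. The result is an equality of relative $(2n-2)$-forms on $S\times\Spec A$. On the right only the component of the Atiyah class along $S$ contributes, since $\sigma^n$ has top degree. By (a), (c) and Step 1, the right side is a non-zero constant times $c\,t^{j-1}\,\pi_Y\con\sigma_Y^n$. On the left we move $\kappa$ to the other factor. For some constant $c'\neq0$ we obtain
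\begin{equation}\label{forms}
\int_{\wt{\mc X}_j}\ch_{2n-1}(F)\wedge(\kappa\con\sigma_t^n)=c'c\,t^{j-1}\sigma_Y^{n-1}.
\end{equation}

We now pass to de Rham cohomology. The Gauss--Manin connection $\nabla$ identifies the relative de Rham cohomology of $\wt{\mc X}_j\times S$ with $H^*(\wt X\times S,\C)\otimes A$. The class $\ch_{2n-1}(F)$ is the leading term, for the filtration by the degree of forms, of the de Rham Chern character. The latter is horizontal (cf. \cite{Blo72} and \cite[\S5]{BF03}), so it corresponds to $\ch_{2n-1}(L\nu^*E_S)\otimes1$. Similarly, $\kappa\con\sigma_t^n$ is the leading term of $\nabla_t\sigma_t^n\in F^{2n-1}$. Hence the left side of \eqref{forms} is a closed form representing $\psi(\nabla_t\sigma_t^n)$, where
\[
\psi:H^{2n}(\wt X,\C)\longrightarrow H^{2n-2}(S,\C)
\]
is the correspondence defined by the algebraic class $\ch_{2n-1}(L\nu^*E_S)$.

\emph{Step 3: $c=0$.} Extend this algebraic class to $\wt X\times\wt Y$. This lifts $\psi$ to a map $\bar\psi:H^{2n}(\wt X,\C)\to H^{2n-2}(\wt Y,\C)$ of bidegree $(-1,-1)$, which does not depend on $\mc X$. The classes in $H^{2n-2}(\wt Y,\C)$ that vanish on $S$ are supported on a divisor, so they have no component of type $(2n-2,0)$. Taking this component in \eqref{forms} gives
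\begin{equation}\label{final}
\bar\psi\big((\nabla_t\sigma_t^n)^{2n-1,1}\big)=c'c\,t^{j-1}\sigma_Y^{n-1}\qquad\text{in }H^{2n-2,0}(\wt Y)\otimes A .
\end{equation}
Here the Hodge components are those of the central fiber $\wt X$.

Apply \eqref{final} first with $j=1$, to a deformation with arbitrary Kodaira--Spencer class $\eta$. In this case $c=0$ by (b), and $(\nabla_t\sigma_t^n)^{2n-1,1}=n\sigma^{n-1}\eta^\flat$. Hence $\bar\psi$ vanishes on $\sigma^{n-1}H^{1,1}(X)$. For arbitrary $j$, the class of $\sigma_t$ is a power series with coefficients in $H^2(X,\C)$. So $(\nabla_t\sigma_t^n)^{2n-1,1}$ lies in $\sigma^{n-1}H^{1,1}(X)\otimes A$. The left side of \eqref{final} is therefore zero, and $c=0$.
\end{proof}

\section{Birationality}\label{sect birational}

Let $k=\C(Y)$ and let $\xi\in Y(k)$ be the generic point. For a $k$-point $p$ of a variety we write $\OO_p$ for the corresponding skyscraper sheaf on the base change to $k$.

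\begin{thm}\label{thm filtered}
Let $\Phi:D^b(X)\to D^b(Y)$ be an equivalence that maps $\HH^2_{lt}(X)$ onto $\HH^2_{lt}(Y)$. Then there is a birational map $f:Y\dashrightarrow X$ such that
\[
[\Phi^{-1}(\OO_\xi)]=\pm[\OO_{f(\xi)}]\qquad\text{in }G_0(X_k).
\]
\end{thm}

The complex $\Phi^{-1}(\OO_\xi)$ may well be supported on all of $X_k$, so the map $f$ cannot be read off from its support. We will show that after a suitable twist it deforms to the structure sheaf of a point.

Fix an ample line bundle $L$ on $X$, set $h=c_1(L)$, and let $\eta\in H^1(X,T_X)$ be the class with $\eta^\flat=h$. We need three lemmas.

\begin{lemma}\label{lem even}
Let $G$ be a coherent sheaf on $\wt X_k$ that extends flatly to the first order deformation $\wt\eta$. Then $x\mapsto\chi(G\otimes L^x)$ is an even polynomial.
\end{lemma}

\begin{proof}
Let $P=\langle\sigma,h,\bs\rangle$, and give these three classes the weights $2,0,-2$. By Lemma \ref{lem D}(3), $D_\eta$ sends $\sigma$ to $h$ and $h$ to a non-zero multiple of $\bs$. So it is the lowering operator of an irreducible representation of $\mathfrak{sl}_2$ on $P$. Computing in Hodge cohomology over $k$, consider the functional
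\[
\Sym^jP\longrightarrow k,\qquad \gamma\longmapsto\int_{\wt X}\ch(G)\td(\wt X)\,\gamma .
\]
It has weight zero, and by Lemma \ref{lem D}(2) it vanishes on the image of $D_\eta$. Hence it is $\mathfrak{sl}_2$-invariant. For odd $j$ the representation $\Sym^jP$ has no trivial summand, so $\int\ch(G)\td(\wt X)h^j=0$. The lemma now follows from Riemann--Roch.
\end{proof}

\begin{lemma}\label{lem finite}
Let $M$ and $N$ be coherent sheaves on a polarized projective scheme over a field. Only finitely many polynomials are at the same time the Hilbert polynomial of a subsheaf of $M$ and of a quotient of $N$.
\end{lemma}

\begin{proof}
Order polynomials by their values at large integers. The Hilbert polynomials of the quotients of a fixed sheaf contain no infinite strictly decreasing sequence. Indeed, passing to initial modules reduces this to quotients of a fixed free graded module by monomial submodules, and in any infinite sequence of monomial submodules some term contains a later one \cite{Mac01}. Consequently, the Hilbert polynomials of the subsheaves of a fixed sheaf contain no infinite strictly increasing sequence. A totally ordered set with both properties is finite.
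\end{proof}

\begin{lemma}\label{lem mumford}
For finitely generated fields $K\supset\C$ there are homomorphisms $\mu:G_0(Y_K)\to\Omega^{2n}_{K/\C}$, compatible with field extensions, with the following property. For $p\in Y(K)$ we have $\mu[\OO_p]=p^*\sigma_Y^n$ if $p$ is dominant, and $\mu[\OO_p]=0$ otherwise.
\end{lemma}

\begin{proof}
Pulling back $\sigma_Y^n$ and taking traces defines a homomorphism $CH_0(\wt Y_K)_\Q\to\Omega^{2n}_{K/\C}$ \cite{Mum68}. It kills the cycles supported on the exceptional locus, so it factors through $CH_0(U_K)_\Q$. Compose it with the restriction to $U_K$ and the component $\ch_{2n}$ of the Chern character.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm filtered}]
Let $E=\Phi^{-1}(\OO_\xi)$, a perfect complex on $X_k$. Choose a locally trivial deformation of $X$ over a disc with Kodaira--Spencer class $\eta$. Its completion, base changed to $k$, is a formal scheme $\mathfrak X$ over $R=k[[t]]$. Let $\nu:\wt{\mathfrak X}\to\mathfrak X$ be the simultaneous resolution. Choose an exceptional divisor $B$ on $\wt X$ such that $-B$ is $\nu$-ample. It extends to $\wt{\mathfrak X}$.

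By \eqref{twist}, Proposition \ref{prop lift} applies to the composition of $\Phi^{-1}$ with the tensor product by $L^m$. So for every $m\in\Z$ the complex $E\otimes L^m$ extends to a perfect complex $\mc E_m$ on $\mathfrak X$.

\emph{Step 1: for some $m$, the generic fiber of $\mc E_m$ has finite support.} Let $\mc H^i$ be the cohomology sheaves of $L\nu^*\mc E_m$. Let $\mc T^i\subset\mc H^i$ be the subsheaf of sections killed by a power of $t$, and set
\[
\mc G^i=\mc H^i/\mc T^i,\qquad G^i_m=\mc G^i/t\mc G^i,\qquad K^i_m=\ker(t:\mc T^i\to\mc T^i).
\]
Let $M^i=\mc H^i(L\nu^*E)$, which does not depend on $m$. On $\wt X_k$ there are exact sequences
\begin{gather*}
0\to\mc H^i/t\mc H^i\to M^i\otimes L^m\to K^{i+1}_m\to0,\\
0\to\mc T^i/t\mc T^i\to\mc H^i/t\mc H^i\to G^i_m\to0 .
\end{gather*}
By d\'evissage, the kernel and the cokernel of $t$ on $\mc T^i$ have the same class in $G_0(\wt X_k)$. Hence the quotient $K^i_m\otimes L^{-m}$ of $M^{i-1}$ has the same Hilbert polynomial, for a fixed polarization of $\wt X$, as a subsheaf of $M^i$. By Lemma \ref{lem finite}, as $m$ varies these quotients belong to finitely many Quot schemes. So they have finitely many numerical classes. The same is then true of
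\[
[G^i_m\otimes L^{-m}]=[M^i]-[K^i_m\otimes L^{-m}]-[K^{i+1}_m\otimes L^{-m}].
\]
Only finitely many $M^i$ are non-zero. Hence there are integers $m\ne m'$ such that
\[
\chi\big(G^i_m(-lB)\otimes L^{x-m}\big)=\chi\big(G^i_{m'}(-lB)\otimes L^{x-m'}\big)\qquad\text{for all }i,l,x .
\]

The sheaf $\mc G^i(-lB)$ is flat over $R$. By Lemma \ref{lem even}, this polynomial in $x$ is symmetric about $m$, and likewise about $m'$. It is therefore periodic, hence constant. For $l\gg0$ it is a shift of the Hilbert polynomial of $\nu_*(G^i_m(-lB))$, a sheaf with support $\nu(\Supp G^i_m)$. So the union $\Sigma\subset X_k$ of the sets $\nu(\Supp G^i_m)$ is finite. By Nakayama's lemma, the sheaves $\mc H^i$ are killed by a power of $t$ away from $\nu^{-1}(\Sigma)$. Since $X$ has rational singularities, $\mc E_m=R\nu_*L\nu^*\mc E_m$. Hence the cohomology sheaves of $\mc E:=\mc E_m$ are, modulo $t$-power torsion, supported on $\Sigma$ and thus finite over $R$.

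\emph{Step 2: $[E]=\pm[\OO_p]$ for some $p\in X(k)$.} The perfect complex $R\Hom(\mc E,\mc E)$ of $R$-modules reduces modulo $t$ to $R\Hom(\OO_\xi,\OO_\xi)$. Hence $\Ext^{<0}(\mc E,\mc E)=0$ and $\Hom(\mc E,\mc E)=R$. After inverting $t$, the complex $\mc E$ has cohomology sheaves of finite length, no negative self-extensions, and endomorphism ring $k((t))$.

We now use the usual argument for point objects \cite{BO01}. Since this complex is indecomposable, it is supported at a single point of the generic fiber. It has only one cohomology sheaf, because a non-zero map from the top cohomology sheaf to the bottom one would give a negative self-extension. A sheaf of finite length with endomorphism ring $k((t))$ is the structure sheaf of a $k((t))$-rational point.

So, modulo torsion, one cohomology sheaf of $\mc E$ is free of rank one over $R$ and the others vanish. The reduction of this sheaf modulo $t$ is $\OO_p$ for some $p\in X(k)$. As in Step 1, the torsion sheaves contribute zero to the class of the special fiber. Thus $[E\otimes L^m]=\pm[\OO_p]$, and so $[E]=\pm[\OO_p]$. The point $p$ is a rational map $f:Y\dashrightarrow X$.

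\emph{Step 3: $f$ is birational.} Applying $\Phi$ gives $\Phi[\OO_{f(\xi)}]=\pm[\OO_\xi]$ in $G_0(Y_k)$. The left side is defined over the function field $k'\subset k$ of the image of $f$. Since $\mu[\OO_\xi]\ne0$, Lemma \ref{lem mumford} shows that $\Omega^{2n}_{k'/\C}\ne0$. Hence $f$ is dominant.

Exchanging $X$ and $Y$, we obtain a dominant rational map $g:X\dashrightarrow Y$ with the analogous property for $\Phi$. Extend that equality from $\C(X)$ to $k$ by means of $f$. We get
\[
[\OO_\xi]=\pm\Phi[\OO_{f(\xi)}]=\pm[\OO_{gf(\xi)}].
\]
By Lemma \ref{lem mumford}, $(gf)^*\sigma_Y^n=\pm\sigma_Y^n$. Integrating $(\sigma_Y\bs_Y)^n$ shows that $gf$ has degree one, and therefore so does $f$.
\end{proof}

Combining Theorems \ref{thm lt} and \ref{thm filtered} we obtain our main result.

\begin{thm}\label{main}
Let $X$ and $Y$ be projective irreducible symplectic varieties with $\Q$-factorial terminal singularities. Suppose that $X$ is singular and that $b_2(X)\ge5$. If $D^b(X)\cong D^b(Y)$, then $X$ and $Y$ are birational. Moreover, every equivalence satisfies the conclusion of Theorem \ref{thm filtered}.
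\end{thm}

\begin{cor}\label{cor general}
Let $X$ and $Y$ be as in Theorem \ref{main}, and let $\Psi:D^b(Y)\to D^b(X)$ be an equivalence.
\begin{enumerate}
\item $X$ and $Y$ are deformation equivalent under a locally trivial deformation, and $H^2(X,\Z)$ and $H^2(Y,\Z)$ are Hodge isometric.
\item For a given $X$ there are only finitely many such $Y$ up to isomorphism. If $X$ has Picard number one, then $Y\cong X$.
\item If $y\in Y$ is a smooth point and $\Psi(\OO_y)$ is a shift of a sheaf, then this sheaf has length one. In particular the kernel of $\Psi$ cannot be a sheaf of positive rank, or an extension of a Poincar\'e bundle on the smooth fibers of a Lagrangian fibration.
\end{enumerate}
\end{cor}

\begin{proof}
Birational $\Q$-factorial terminal symplectic varieties are the central fibers of two locally trivial families that are isomorphic over the punctured disc \cite[Thm.~6.16]{BL22}, see also \cite{Sac23}. This gives (1). When $b_2\ge5$ there are finitely many such birational models \cite{LMP24}. The birational map is an isomorphism in codimension one, so in Picard number one it preserves ample classes and is an isomorphism. This gives (2). For (3), the Hilbert polynomial is constant in the perfect family $\Psi(\OO_y)$, $y\in U$. At the generic point it equals $\pm1$.
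\end{proof}

\section{The case of moduli spaces on K3 categories}\label{sect moduli}

Let $\mc D$ be the derived category of a (twisted) K3 surface, or the Kuznetsov component of a smooth cubic fourfold. Let $v=mv_0$ be a Mukai vector with $v_0$ primitive, $m\ge2$, $v_0^2\ge2$ and $(m,v_0^2)\ne(2,2)$. Let $\tau\in\Stab^\dagger(\mc D)$ be $v$-generic. By the main results of \cite{Sac23}, which build on \cite{KLS06,PR23}, the moduli space $M_v(\mc D,\tau)$ is a projective irreducible symplectic variety with factorial terminal singularities, singular along the strictly semistable locus. Its deformation class determines $m$ and $v_0^2$, and its second integral cohomology is $v^\perp$. In particular $b_2=23$, so Theorem \ref{main} and Corollary \ref{cor general} apply.

\begin{cor}\label{cor moduli}
Let $M=M_v(\mc D,\tau)$ be as above.
\begin{enumerate}
\item Every $\Q$-factorial terminal irreducible symplectic variety that is derived equivalent to $M$ is birational to $M$.
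\item If $\mc D$ is the Kuznetsov component of a very general cubic fourfold, then such a variety is isomorphic to $M$.
\item If $M'=M_{m'v_0'}(\mc D',\tau')$ is another such moduli space and $D^b(M)\cong D^b(M')$, then $m=m'$, $v_0^2=(v_0')^2$, and $H^2(M,\Z)$ and $H^2(M',\Z)$ are Hodge isometric.
\end{enumerate}
\end{cor}

\begin{proof}
Only (2) needs a comment. For a very general cubic fourfold the algebraic Mukai lattice has rank two, so $M$ has Picard number one.
\end{proof}

\begin{rem}
For $m=1$, item (1) is false \cite{Plo07,MMY20}, and the Beauville--Mukai systems of \cite{ADM16} have the Poincar\'e equivalences that Corollary \ref{cor general}(3) excludes. The spaces $M_{v_0}$ and $M_{mv_0}$ have the same second cohomology, so this difference is not visible in their periods. It is caused by the strictly semistable locus, through the relation in Proposition \ref{prop relations}(2).
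\end{rem}

\end{document}
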